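\documentclass[11pt]{amsart}

\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{parskip}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Corollary}[equation]{Corollary}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem*{Theorem*}{Theorem}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\newtheorem{Remark}[equation]{Remark}

\def\C{\mathbb{C}}
\def\R{\mathbb{R}}
\def\D{\mathbb{D}}
\def\T{\mathbb{T}}
\def\N{\mathbb{N}}
\def\cI{\mathcal{I}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cS{\mathcal{S}}
\def\cZ{\mathcal{Z}}
\def\cB{\mathcal{B}}
\def\vt{\mathbin{\overline{\otimes}}}

\def\phi{\varphi}
\def\leq{\leqslant}
\def\geq{\geqslant}
\def\subset{\subseteq}

\title[Analytic Toeplitz operators]{Unitary equivalence and reducing subspaces of analytic Toeplitz operators}
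\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the analytic Toeplitz operators on the Hardy space up to unitary equivalence and find all of their reducing subspaces. The symbol is an arbitrary Smirnov function, so the results cover every bounded analytic symbol as well as the symmetric operators with real Smirnov symbols. Two such operators are unitarily equivalent exactly when their symbols come from a single function by composition with inner functions of the same degree. The reducing projections always generate an algebra of finite or infinite matrices over the von Neumann algebra of a free group. We also decide when two of these operators are intertwined by a non-zero bounded operator. The proofs rest on a Riemann surface built from Sarason's representation of the symbol.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the operator $T_\phi$ of multiplication by an analytic function $\phi$ on the Hardy space $H^2$ of the open unit disk $\D$. The symbol $\phi$ may be any bounded analytic function or, more generally, any member of the Smirnov class $N^+$. We determine exactly what $T_\phi$ remembers about $\phi$, and all the ways in which $T_\phi$ splits as an orthogonal sum. Our three main theorems are stated first, and the notation is explained after them. \emph{Symbols and inner functions are non-constant throughout.}

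\begin{Theorem*}
For $\phi,\psi\in N^+$, the operators $T_\phi$ and $T_\psi$ are unitarily equivalent if and only if
$$\phi=f\circ\theta_1\quad\mbox{and}\quad\psi=f\circ\theta_2$$
for some $f\in N^+$ and some inner functions $\theta_1,\theta_2$ of the same degree.
\end{Theorem*}

\begin{Theorem*}
Every $\phi\in N^+$ can be written as $f\circ\theta$, where $\theta$ is inner and $f\in N^+$ is invariant under a free Fuchsian group $\Gamma$, in such a way that the von Neumann algebra generated by the reducing projections of $T_\phi$ is isomorphic to
$$L(\Gamma)\vt\cB(K_\theta).$$
In particular, $T_\phi$ is reducible if and only if $\phi$ is a function of an inner function of degree greater than one, or $\phi\circ\gamma=\phi$ for an automorphism $\gamma$ of $\D$ other than the identity.
\end{Theorem*}

\begin{Theorem*}
For $\phi,\psi\in N^+$, there is a non-zero bounded operator $X$ with $XT_\phi\subset T_\psi X$ if and only if
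$$\phi\circ\omega=\psi\circ u$$
for some inner function $u$ and some analytic $\omega:\D\to\D$.
\end{Theorem*}

Here $K_\theta=H^2\ominus\theta H^2$, and $\deg\theta=\dim K_\theta$ is infinite unless $\theta$ is a finite Blaschke product. We write $\cB(K_\theta)$ for the bounded operators on $K_\theta$, and $L(\Gamma)$ for the von Neumann algebra generated by the left regular representation of $\Gamma$. The trivial group counts as free.

Our starting point is the work of Ferguson and Ross \cite{FR} on the ranges and valences of real Smirnov functions, the members of $N^+$ with real boundary values. For such a symbol $T_\phi$ is a symmetric operator, and the valence of $\phi$ reflects its deficiency indices. The finite valences are described in \cite{FR} by means of Riemann surfaces spread over the plane. Valence, however, is far from determining the operator (Example \ref{E:cubic}), and one would like geometric data that do. We will see that the right data are again a Riemann surface spread over the plane, together with a single multiplicity.

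Let us fix some notation. We refer to \cite{Duren} for Hardy spaces and write $k_z(\xi)=(1-\overline z\xi)^{-1}$ for the reproducing kernel of $H^2$. The domain of $T_\phi$ is $\{h\in H^2:\phi h\in H^2\}$. Sarason \cite{Sarason} showed that each $\phi\in N^+$ can be written as
\begin{equation}\label{pair}
\phi=\frac ba,\qquad a,b\in H^\infty,\quad a\mbox{ outer},\quad |a|^2+|b|^2=1\mbox{ a.e.\ on }\T=\partial\D,
\end{equation}
and that the domain of $T_\phi$ is $aH^2$. We call $(a,b)$ the \emph{canonical pair} of $\phi$. It is unique up to a common unimodular constant. Thus
\begin{equation}\label{graph}
J_\phi h=(ah,bh)
\end{equation}
is an isometry of $H^2$ onto the graph of $T_\phi$. The function
$$\rho_\phi=|a|^2+|b|^2=|a|^2(1+|\phi|^2)$$
has radial limit $1$ almost everywhere. It is subharmonic and non-constant, so $\rho_\phi<1$ on $\D$.

Let $\cI(\phi,\psi)$ be the space of bounded operators $X$ with $XT_\phi\subset T_\psi X$. This says that $X\oplus X$ maps the graph of $T_\phi$ into the graph of $T_\psi$. Put
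$$\cV(\phi,\psi)=\{X\in\cI(\phi,\psi):X^*\in\cI(\psi,\phi)\},\qquad\cV(\phi)=\cV(\phi,\phi).$$
Then $X\in\cV(\phi,\psi)$ precisely when $X\oplus X$ intertwines the orthogonal projections onto the two graphs. All of these spaces are closed in the weak operator topology, and $\cV(\phi)$ is a von Neumann algebra whose projections are the reducing projections of $T_\phi$.

There are three familiar ways of producing intertwining operators. Our theorems say, in effect, that the three problems above are governed by these and nothing else.

\begin{Example}\label{E:inner}
If $\theta$ is inner, then $H^2=\bigoplus_{n\geq0}\theta^nK_\theta$. Hence
$$W_\theta:H^2\otimes K_\theta\to H^2,\qquad W_\theta(h\otimes k)=k\,(h\circ\theta),$$
is unitary, and it carries $T_F\otimes I$ to $T_{F\circ\theta}$ for each $F\in H^\infty$. So $T_{F\circ\theta}$ is a direct sum of $\deg\theta$ copies of $T_F$.
\end{Example}

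\begin{Example}\label{E:auto}
If $\gamma$ is an automorphism of $\D$, then
$$U_\gamma h=\sqrt{\gamma'}\,(h\circ\gamma)$$
is a unitary operator on $H^2$, defined up to sign. When $\phi\circ\gamma=\phi$ we have $U_\gamma\in\cV(\phi)$.
\end{Example}

\begin{Example}\label{E:sub}
If $\omega:\D\to\D$ is analytic, then $C_\omega h=h\circ\omega$ is bounded on $H^2$ by Littlewood's theorem, and $C_\omega\in\cI(\phi,\phi\circ\omega)$.
\end{Example}

For bounded symbols these problems have a long history. Nordgren \cite{Nordgren} asked in 1967 whether every reducible $T_\phi$ arises from Example \ref{E:inner}, and Deddens and Wong \cite{DW} posed related questions on the commutant. Abrahamse \cite{Abrahamse} gave a negative answer, using the covering map of an annulus; see also \cite{AB,Ball}. Covering maps were studied further by Abrahamse and Douglas \cite{AD} and by Cowen \cite{Cowen1}. Guo and Huang \cite{GH} found free group factors in the analogous problem for covering maps on the Bergman space.

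The best general results known to us assume that the inner factor of $\phi-\phi(z_0)$ is a finite Blaschke product for some $z_0\in\D$. Under this finite valence hypothesis, Thomson \cite{Thomson} and Cowen \cite{Cowen1} identified the commutant of $T_\phi$ with that of a finite Blaschke product, and Cowen \cite{Cowen2} proved our first theorem. The intertwining problem goes back to Deddens \cite{Deddens} and was taken up by Bourdon and Shapiro \cite{BS}, who related it to range containment and subordination. Stephenson \cite{Stephenson} made a function theoretic study of the pairs $(u,\omega)$ with $\phi\circ u=\phi\circ\omega$. For symmetric $T_\phi$, Aleman, Martin, and Ross \cite{AMR} approached unitary equivalence through the Liv\v{s}ic characteristic function. To our knowledge, none of the three theorems was previously known for general bounded symbols.

As in the work of Thomson and Cowen, we describe an intertwining operator by coefficients on the curve $\psi(z)=\phi(\zeta)$. When the valence is infinite, the boundary behavior of this curve can be very wild, and two new ideas replace the study of it. First, the isometry \eqref{graph} can be iterated, and this forces an inequality between the outer functions in \eqref{pair} wherever the coefficients do not vanish. Second, averaging over the characters of automorphic Blaschke products produces a trace on the algebra of reducing projections.

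\section{The surface of a Smirnov function}

The surface we need is that of $\log|a|$, regarded as a multivalued function of $\phi$. We use the analytic configuration of Weierstrass \cite{Weyl}, with harmonic functions in place of analytic ones.

An \emph{element} is a triple $(w,k,\ell)$, where $w\in\C$, $k\geq1$ is an integer, and $\ell$ is a germ at $0$ of a real harmonic function. We require that
$$e^{2\ell(0)}(1+|w|^2)<1,$$
and that the $k$ germs $\ell(\epsilon t)$, $\epsilon^k=1$, be distinct. These $k$ germs are considered to define the same element, and we think of $\ell(t)$ as a $k$-valued function of $w+t^k$. Each small $t\neq0$ then determines an element with $k=1$ centered at $w+t^k$, and different $t$ determine different elements. With $t$ as a local coordinate, the set $\cS$ of all elements becomes a disjoint union of Riemann surfaces. The Hausdorff property follows from the identity theorem. The formulas
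$$g=w+t^k,\qquad L=\ell(t)$$
define an analytic function $g$ and a harmonic function $L$ on $\cS$, and
$$\sigma:=e^{2L}(1+|g|^2)<1.$$

\begin{Lemma}\label{L:univ}
Let $F$ be a non-constant analytic function and $\Lambda$ a real harmonic function on a connected Riemann surface $Y$, with $e^{2\Lambda}(1+|F|^2)<1$. Then there is exactly one analytic map $p:Y\to\cS$ with $g\circ p=F$ and $L\circ p=\Lambda$.
\end{Lemma}

\begin{proof}
Near a given point, choose a coordinate $s$ in which $F=w+s^n$. The $n$th roots of unity $\epsilon$ with $\Lambda(\epsilon s)\equiv\Lambda(s)$ form a group, of order $d$ say. Then $\Lambda(s)=\ell(s^d)$, the triple $(w,n/d,\ell)$ is an element, and $t=s^d$ defines a local solution. Any solution must send a point where $dF\neq0$ to the element given by the germ of $\Lambda\circ F^{-1}$. Such points are dense, so solutions are unique and the local solutions fit together.
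\end{proof}

Let $\phi\in N^+$ have canonical pair $(a,b)$. Since $\rho_\phi<1$, the lemma applies to $F=\phi$ and $\Lambda=\log|a|$. We denote the resulting map by $p_\phi:\D\to\cS$. The \emph{surface of $\phi$} is the component $R_\phi$ of $\cS$ which contains $p_\phi(\D)$.

\begin{Theorem}\label{T:fact}
If $\phi\in N^+$, there is a universal covering map $\pi:\D\to R_\phi$, and its group $\Gamma$ of covering transformations is free. The function $f=g\circ\pi$ belongs to $N^+$ and satisfies $p_f=\pi$. Moreover,
$$\phi=f\circ\theta,$$
where $\theta:\D\to\D$ is a lift of $p_\phi$, and $\theta$ is inner.
\end{Theorem}

We call this the \emph{canonical factorization} of $\phi$. It is unique up to an automorphism of $\D$ inserted between $f$ and $\theta$. If $R_\phi=R_\psi$, the same $f$ serves for both $\phi$ and $\psi$.

The proof uses some standard facts about composition. Let $\omega:\D\to\D$ be analytic and non-constant, and denote radial limits by an asterisk. By L\"owner's lemma, the preimage under $\omega^*$ of a null subset of $\T$ is null. If $\omega$ is inner, then $\omega^*$ carries Lebesgue measure to harmonic measure at $\omega(0)$. By a theorem of Ryff \cite{Ryff}, $(h\circ\omega)^*=h^*\circ\omega^*$ almost everywhere on $\{|\omega^*|=1\}$ for each $h\in H^\infty$. In particular,
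\begin{equation}\label{ryff}
\rho_\phi\circ\omega\mbox{ has radial limit }1\mbox{ a.e.\ on }\{|\omega^*|=1\}.
\end{equation}

\begin{Lemma}\label{L:comp}
If $\phi\in N^+$ has canonical pair $(a,b)$ and $\theta$ is inner, then $\phi\circ\theta\in N^+$ has canonical pair $(a\circ\theta,b\circ\theta)$. Furthermore, $W_\theta$ carries $T_\phi\otimes I$ to $T_{\phi\circ\theta}$.
\end{Lemma}

\begin{proof}
As $a$ is outer, $-\log|a|$ is the increasing limit of the bounded harmonic functions
\begin{equation}\label{hn}
h_n=\mbox{the Poisson integral of }\min(-\log|a^*|,n).
\end{equation}
So $-\log|a\circ\theta|$ is also an increasing limit of bounded harmonic functions, which means that $a\circ\theta$ is outer. The first statement now follows from \eqref{ryff}. For the second, apply Example \ref{E:inner} to $a$ and $b$, and compare the graphs using \eqref{graph}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:fact}]
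Suppose the universal cover of $R_\phi$ were the plane or the sphere. Then the negative harmonic function $L$ would be constant on $R_\phi$, so $g$ would be bounded and hence constant, which is false. Thus $\pi$ exists. Since $g$ is non-constant, $R_\phi$ is not compact, and so its fundamental group $\Gamma$ is free \cite[Ch.~I]{AS}.

Choose $\theta$ with $\pi\circ\theta=p_\phi$. Then $\phi=f\circ\theta$ and $\rho_\phi=\sigma\circ\pi\circ\theta$. At a point where $\theta$ has a radial limit in $\D$, the radial limit of $\rho_\phi$ is less than $1$. Such points form a null set, so $\theta$ is inner.

Let $a_0$ be analytic on $\D$ with $\log|a_0|=L\circ\pi$, and put $b_0=a_0f$. Then $|a_0|^2+|b_0|^2<1$ and $|a_0\circ\theta|=|a|$. If $a_0$ had a non-constant inner factor $S$, then the inner function $S\circ\theta$ would divide the outer function $a$. So $a_0$ is outer and $f\in N^+$. Finally,
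$$(|a_0^*|^2+|b_0^*|^2)\circ\theta^*=1\quad\mbox{a.e.},$$
and $\theta^*$ carries Lebesgue measure to an equivalent measure. Thus $(a_0,b_0)$ is the canonical pair of $f$, and $p_f=\pi$ by Lemma \ref{L:univ}.
\end{proof}

\section{The main intertwining result}

Our result on intertwining operators also identifies the double commutant of $T_\phi$.

\begin{Theorem}\label{T:int}
Let $\phi,\psi\in N^+$.
\begin{enumerate}
\item[(a)] $\cI(\phi,\psi)\neq\{0\}$ if and only if $\phi\circ\omega=\psi\circ u$ for some inner function $u$ and some analytic $\omega:\D\to\D$.
\item[(b)] The bounded operators commuting with every member of $\cI(\phi,\phi)$ are the operators $T_h$, $h\in H^\infty$, such that
$$\phi\circ\omega=\phi\circ u\implies h\circ\omega=h\circ u$$
for all inner $u$ and all analytic $\omega:\D\to\D$.
\end{enumerate}
\end{Theorem}

Let $(a,b)$ and $(\alpha,\beta)$ be the canonical pairs of $\phi$ and $\psi$, and consider the analytic curve
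$$\cZ=\{(z,\zeta)\in\D^2:\psi(z)=\phi(\zeta)\}.$$
Its normalization consists of countably many connected Riemann surfaces, which we call \emph{branches}. Each branch is mapped into $\D^2$ properly and with finite fibers, and the images cover $\cZ$. Both $z$ and $\zeta$ are non-constant analytic functions on every branch.

For $\zeta\in\D$ and $X\in\cI(\phi,\psi)$, define
$$D_\zeta(\xi)=\frac{a(\zeta)b(\xi)-b(\zeta)a(\xi)}{\xi-\zeta},\qquad\Phi_X(z,\zeta)=(XD_\zeta)(z).$$
The bounded function $D_\zeta$ depends analytically on $\zeta$ as an element of $H^2$, so $\Phi_X$ is analytic on $\D^2$. It vanishes at each point $\xi\neq\zeta$ with $\phi(\xi)=\phi(\zeta)$, in the sense that $D_\zeta(\xi)=0$ there, while $D_\zeta(\zeta)=a(\zeta)^2\phi'(\zeta)$. A branch is \emph{active} for $X$ if $\Phi_X$ does not vanish identically on it.

For $h\in H^2$ and $w\in\C$ we have $X((b-wa)h)=(\psi-w)X(ah)$. This gives the observation of Deddens \cite{Deddens} that
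\begin{equation}\label{perp}
X^*k_z\perp(b-wa)H^2\quad\mbox{when }\psi(z)=w.
\end{equation}
Since $(h-h(\zeta))D_\zeta\in(b-\phi(\zeta)a)H^2$, it follows that
\begin{equation}\label{module}
X(hD_\zeta)(z)=h(\zeta)\Phi_X(z,\zeta),\qquad(z,\zeta)\in\cZ,\quad h\in H^2.
\end{equation}

Call $w\in\C$ \emph{regular} for $\phi$ if the inner factor of $\phi-w$ is constant or is a Blaschke product with simple zeros. Rudin \cite{Rudin} proved that this inner factor has no singular part for all $w$ outside a set of capacity zero. As there are only countably many critical values, almost every $w$ is regular.

\begin{Lemma}\label{L:supp}
If $X\in\cI(\phi,\psi)$ and $w=\psi(z)$ is regular for $\phi$, then $X^*k_z$ lies in the closed linear span of
$$\{k_\zeta:\phi(\zeta)=w,\ \Phi_X(z,\zeta)\neq0\}.$$
In particular, if $\Phi_X=0$ on $\cZ$, then $X=0$.
\end{Lemma}

\begin{proof}
Let $y=X^*k_z$. By \eqref{perp}, there is a $G\in H^2$ with $(b-wa)\overline y=\xi G$ on $\T$. If $\phi(\zeta)=w$, then
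$$\Phi_X(z,\zeta)=\langle D_\zeta,y\rangle=a(\zeta)\int_\T\frac{\xi G(\xi)}{\xi-\zeta}\,\frac{|d\xi|}{2\pi}=a(\zeta)G(\zeta).$$
Write $b-wa=B_1B_2O$, where $O$ is outer and $B_1,B_2$ are the Blaschke products formed from the zeros $\zeta$ with $G(\zeta)\neq0$ and $G(\zeta)=0$, respectively. Then
$$B_1\overline y=\xi\,\frac{G}{B_2O}\in\xi N^+\cap L^2=\xi H^2.$$
Thus $y\perp B_1H^2$, which is the first statement. The second follows because the points $z$ with $\psi(z)$ regular are dense in $\D$.
\end{proof}

The next result is the key to the whole paper. Put
$$\kappa(z,\zeta)=\frac{a(\zeta)}{\alpha(z)}.$$

\begin{Proposition}\label{P:dom}
Let $X\in\cI(\phi,\psi)$. For each $n\geq0$ there is an $X_n\in\cI(\phi,\psi)$ with
$$\|X_n\|\leq\|X\|\quad\mbox{and}\quad\Phi_{X_n}=\kappa^n\Phi_X\mbox{ on }\cZ.$$
If $X\in\cV(\phi,\psi)$, then $X_n\in\cV(\phi,\psi)$. Moreover, $|\kappa|\leq1$ on every active branch of $X$.
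\end{Proposition}

\begin{proof}
Let $X_1=J_\psi^*(X\oplus X)J_\phi$, so that $\|X_1\|\leq\|X\|$. Since $X\oplus X$ maps graph into graph, $J_\psi X_1=(X\oplus X)J_\phi$. In particular,
$$\alpha\,X_1h=X(ah),\qquad h\in H^2.$$
If $h$ is in the domain of $T_\phi$, then so is $ah$, and
$$\alpha\,X_1(\phi h)=X(\phi ah)=\psi X(ah)=\alpha\psi\,X_1h.$$
So $X_1\in\cI(\phi,\psi)$, and \eqref{module} with $h=a$ gives $\Phi_{X_1}=\kappa\Phi_X$ on $\cZ$. If $X\in\cV(\phi,\psi)$, the same construction applies to $X^*$, and $(X^*)_1=(X_1)^*$. Hence $X_1\in\cV(\phi,\psi)$. Iteration produces $X_n$.

Now, at each point of $\cZ$,
$$|\kappa(z,\zeta)|^n\,|\Phi_X(z,\zeta)|\leq\|X\|\,\|D_\zeta\|\,\|k_z\|,\qquad n\geq0.$$
Therefore $|\kappa|\leq1$ wherever $\Phi_X\neq0$ on $\cZ$. Such points are dense in an active branch.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:int}]
(a) Suppose that $\phi\circ\omega=\psi\circ u$. Let $\{e_i\}$ be an orthonormal basis of $K_u$, and let $Y_i$ be the coordinate operators of $W_u^*$, so that $h=\sum_ie_i\,((Y_ih)\circ u)$ for $h\in H^2$. By Lemma \ref{L:comp}, $Y_i\in\cI(\psi\circ u,\psi)$. Hence $Y_iC_\omega\in\cI(\phi,\psi)$, and these operators do not all annihilate the function $1$.

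Conversely, let $0\neq X\in\cI(\phi,\psi)$. By Lemma \ref{L:supp} there is an active branch $Z$. It carries non-constant bounded analytic functions, so it is covered by $\D$. Composing the covering map with the coordinates $z$ and $\zeta$, we obtain analytic maps $u,\omega:\D\to\D$ with $\psi\circ u=\phi\circ\omega$. We show that $u$ is inner.

The functions $u$ and $\omega$ cannot both have radial limits in $\D$ at the same point of $\T$. If they did, then, since $Z\to\D^2$ is proper with finite fibers, the image of the radius in $Z$ would converge to a point of $Z$. A tail of the radius would then lie in one relatively compact sheet over a small disk about that point, which is absurd.

So, almost everywhere on $\T$, either $|u^*|=1$ or $|\omega^*|=1$. Proposition \ref{P:dom} gives $|a\circ\omega|\leq|\alpha\circ u|$, and therefore
$$\rho_\phi\circ\omega\leq\rho_\psi\circ u<1.$$
By \eqref{ryff}, $\rho_\psi\circ u$ has radial limit $1$ almost everywhere on $\{|\omega^*|=1\}$. As $\rho_\psi<1$ on $\D$, this forces $|u^*|=1$ at these points as well.

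(b) Take $\psi=\phi$. The unilateral shift belongs to $\cI(\phi,\phi)$, so an operator commuting with all of $\cI(\phi,\phi)$ is of the form $T_h$, $h\in H^\infty$. If $\phi\circ\omega=\phi\circ u$, then $T_h$ commutes with each $Y_iC_\omega$, and so
$$Y_i(h\circ\omega)=Y_iC_\omega T_h1=T_hY_i1=Y_i(h\circ u)$$
for all $i$. Thus $h\circ\omega=h\circ u$.

Conversely, suppose that $h$ satisfies the condition in (b), and let $X\in\cI(\phi,\phi)$. The operator $A=XT_h-T_hX$ belongs to $\cI(\phi,\phi)$, and by \eqref{module},
$$\Phi_A(z,\zeta)=(h(\zeta)-h(z))\Phi_X(z,\zeta)\quad\mbox{on }\cZ.$$
By the proof of (a), each active branch of $X$ is parametrized by a pair $(u,\omega)$ with $u$ inner, so $h(\zeta)=h(z)$ on it. Hence $\Phi_A=0$ on $\cZ$, and $A=0$ by Lemma \ref{L:supp}.
\end{proof}

Taking $h(z)=z$ in (b) tells us when the commutant is as small as possible.

\begin{Corollary}
For $\phi\in N^+$, the commutant $\cI(\phi,\phi)$ equals $\{T_h:h\in H^\infty\}$ if and only if $\phi\circ\omega=\phi\circ u$, with $u$ inner and $\omega:\D\to\D$ analytic, implies that $\omega=u$.
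\end{Corollary}

\section{Controlling the multiplicity}

We now prove precise forms of the first two theorems of the introduction. If $\Gamma$ is a free group of automorphisms of $\D$, we choose the signs in Example \ref{E:auto} arbitrarily on a set of free generators, and define the remaining $U_\gamma$ by the rule $U_{\delta\gamma}=U_\gamma U_\delta$. Then $\gamma\mapsto U_{\gamma^{-1}}$ is a unitary representation of $\Gamma$.

\begin{Theorem}\label{T:alg}
Let $\phi=f\circ\theta$ be the canonical factorization of $\phi\in N^+$, with group $\Gamma$. Then $\cV(f)$ is the von Neumann algebra generated by $\{U_\gamma:\gamma\in\Gamma\}$, it is isomorphic to $L(\Gamma)$, and
$$\cV(\phi)=W_\theta\big(\cV(f)\vt\cB(K_\theta)\big)W_\theta^*.$$
\end{Theorem}

\begin{Theorem}\label{T:equiv}
For $\phi,\psi\in N^+$ the following are equivalent.
\begin{enumerate}
\item[(i)] $T_\phi$ and $T_\psi$ are unitarily equivalent;
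\item[(ii)] $R_\phi=R_\psi$, and the inner functions in the canonical factorizations of $\phi$ and $\psi$ have the same degree;
\item[(iii)] $\phi=F\circ\theta_1$ and $\psi=F\circ\theta_2$ for some $F\in N^+$ and some inner functions $\theta_1,\theta_2$ of the same degree.
\end{enumerate}
Furthermore, if $R_\phi\neq R_\psi$, then $\cV(\phi,\psi)=\{0\}$.
\end{Theorem}

The first step is to show that the inequality in Proposition \ref{P:dom} becomes an equality when the adjoint also intertwines.

\begin{Proposition}\label{P:eq}
If $X\in\cV(\phi,\psi)$, $(z,\zeta)\in\cZ$, and $\Phi_X(z,\zeta)\neq0$, then $p_\psi(z)=p_\phi(\zeta)$.
\end{Proposition}

\begin{proof}
By Proposition \ref{P:dom} and the maximum principle, on each active branch of $X$ either $|\kappa|<1$ everywhere or $\kappa$ is a unimodular constant. There are countably many of these constants. By compactness of $\T^\N$, we can find $n_j\to\infty$ such that their $n_j$th powers all tend to $1$. After passing to a subsequence, $X_{n_j}$ converges weakly to some $Y\in\cV(\phi,\psi)$. On $\cZ$ we have $\Phi_Y=\lim\kappa^{n_j}\Phi_X$. Hence $V=X-Y\in\cV(\phi,\psi)$ satisfies
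\begin{equation}\label{strict}
(z,\zeta)\in\cZ,\ \Phi_V(z,\zeta)\neq0\implies|a(\zeta)|<|\alpha(z)|.
\end{equation}

We claim that $V=0$. Fix $w\in\psi(\D)$ that is regular for both $\phi$ and $\psi$. For $t>0$, define the closed linear spans
\begin{align*}
E_t&=\textstyle\bigvee\{k_\zeta:\phi(\zeta)=w,\ |a(\zeta)|<t\},\\
F_t&=\textstyle\bigvee\{k_z:\psi(z)=w,\ |\alpha(z)|<t\},\\
F_t^+&=\textstyle\bigvee\{k_z:\psi(z)=w,\ |\alpha(z)|\leq t\}.
\end{align*}
By Lemma \ref{L:supp} and \eqref{strict}, $V^*F_t^+\subset E_t$. Applying Lemma \ref{L:supp} and Proposition \ref{P:dom} to $V^*\in\cI(\psi,\phi)$, we also get $VE_t\subset F_t$. So for $y\in F_t^+\ominus F_t$,
$$\|V^*y\|^2=\langle VV^*y,y\rangle=0.$$

We check that the mutually orthogonal spaces $F_t^+\ominus F_t$ span $K_B$, where $B$ is the Blaschke product with zero set $\psi^{-1}(w)$. Let $P_t$ be the projection onto $F_t^+\ominus F_t$, and let $B_t$ be the subproduct of $B$ formed from the zeros with $|\alpha(z)|=t$. Only countably many $t$ matter. Fix $\eta\in\D$ with $B(\eta)\neq0$, and put $q_t=|B_t(\eta)|^2$, so that $\sum_t(1-q_t)<\infty$. Then
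$$\sum_t\frac{\|P_tk_\eta\|^2}{\|k_\eta\|^2}=\sum_t(1-q_t)\prod_{s<t}q_s=1-\prod_tq_t=\frac{\|P_{K_B}k_\eta\|^2}{\|k_\eta\|^2}.$$
The middle equality is a telescoping sum for finitely many $t$, and follows in general by dominated convergence. So the projection $P_{K_B}-\sum_tP_t$ annihilates all of these kernels $k_\eta$, and is zero.

Thus $V^*k_z=0$ whenever $\psi(z)=w$. As this holds for almost every $w\in\psi(\D)$, the claim follows.

We now know that $X=Y$. Since $\Phi_Y$ vanishes on each branch where $|\kappa|<1$, we have $|a(\zeta)|=|\alpha(z)|$ on every active branch of $X$. On such a branch the maps $p_\psi(z)$ and $p_\phi(\zeta)$ have the same compositions with $g$ and with $L$. They coincide by Lemma \ref{L:univ}.
\end{proof}

Next we study $\cV(f)$, where $f=g\circ\pi$ is as in Theorem \ref{T:fact}. From now on $(a,b)$ denotes the canonical pair of $f$. Both $f$ and $\log|a|=L\circ\pi$ are $\Gamma$-invariant. Let $\D_0$ be the dense, $\Gamma$-invariant set of points $z$ for which $f(z)$ is regular for $f$. For $X\in\cV(f)$ and $\gamma\in\Gamma$, define the meromorphic function
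$$c_\gamma^X(z)=\frac{\Phi_X(z,\gamma z)}{D_{\gamma z}(\gamma z)}.$$
It is finite on $\D_0$, and its value at a point of $\D_0$ is a weakly continuous linear functional of $X$. Since $p_f=\pi$, Proposition \ref{P:eq} and Lemma \ref{L:supp} show that
\begin{equation}\label{orbit}
X^*k_z\in\textstyle\bigvee\{k_{\gamma z}:c_\gamma^X(z)\neq0\},\qquad z\in\D_0.
\end{equation}
Thus $X$ is determined by its coefficients $c_\gamma^X$. Also, for $z\in\D_0$ and $h\in H^2$,
\begin{equation}\label{coef}
(Xh)(z)=c_\gamma^X(z)\,h(\gamma z)\quad\mbox{if $h$ vanishes on }\Gamma z\setminus\{\gamma z\}.
\end{equation}
Indeed, subtracting a multiple of $D_{\gamma z}$ from $h$ leaves a function which vanishes on $\Gamma z$, and hence is orthogonal to $X^*k_z$. Formula \eqref{coef} characterizes $c_\gamma^X(z)$. We write $e$ for the identity of $\Gamma$.

\begin{Lemma}\label{L:trace}
For each $X\in\cV(f)$, the coefficient $c_e^X$ is a constant $\tau(X)$, and $|\tau(X)|\leq\|X\|$.
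\end{Lemma}

\begin{proof}
Call $\mu:\Gamma\to\C$ a \emph{multiplier} if for each $X\in\cV(f)$ there is an $X^\mu\in\cV(f)$ with $\|X^\mu\|\leq\|X\|$ whose coefficients are $\mu(\gamma)c_\gamma^X$. The multipliers form a convex set that is closed under products. By weak compactness it is also closed under pointwise limits of sequences.

Let $G$ be the intersection of all subgroups of $\Gamma$ whose indicator functions are multipliers; $\Gamma$ itself is one such subgroup. Since $\Gamma$ is countable, $G$ is the intersection of countably many of them, and so $1_G$ is a multiplier. The map $X\mapsto X^{1_G}$ is a linear, unital contraction on a $C^*$-algebra. It is therefore positive, and it preserves adjoints. We will show that $G=\{e\}$.

\emph{Step 1: an invariant Blaschke product.} Fix $z_0\in\D_0$. The orbit $Gz_0$ lies in the zero set of $f-f(z_0)$, so it is the zero set of a Blaschke product $B$ with simple zeros. There is a unitary character $\chi$ of $G$ such that
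$$B\circ\gamma=\chi(\gamma)B,\qquad\gamma\in G.$$
Let $X\in\cV(f)$ and $Y=X^{1_G}$. The coefficients of both $Y$ and $Y^*=(X^*)^{1_G}$ vanish off $G$. By \eqref{orbit}, $K_B$ is invariant under $Y^*$ and $Y$, and so $BH^2$ reduces $Y$. The operator $Y'=T_B^*YT_B$ then satisfies
$$B\,Y'h=Y(Bh),\qquad B\,Y'^*h=Y^*(Bh),\qquad h\in H^2.$$
It follows that $Y'\in\cV(f)$, and \eqref{coef} shows that $B\,c_\gamma^{Y'}=(B\circ\gamma)\,c_\gamma^Y$. Hence $\chi$, extended by zero off $G$, is a multiplier. So is
$$\lim_{N\to\infty}\frac1N\sum_{n=1}^N\chi^n=1_{\ker\chi}.$$
The minimality of $G$ gives $\ker\chi=G$. In other words, $B$ is $G$-invariant.

\emph{Step 2: $B$ identifies only points of the same orbit.} Let $z_1\in\D\setminus Gz_0$ and $\lambda=B(z_1)$. The inner function $(B-\lambda)/(1-\overline\lambda B)$ vanishes on $Gz_1$, so it is divisible by the Blaschke product $B_1$ of that orbit. Its modulus at $z_0$ is
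$$|B(z_1)|=\prod_{\gamma\in G}\left|\frac{z_1-\gamma z_0}{1-\overline{z_1}\,\gamma z_0}\right|=\prod_{\gamma\in G}\left|\frac{z_0-\gamma^{-1}z_1}{1-\overline{z_0}\,\gamma^{-1}z_1}\right|=|B_1(z_0)|.$$
By the maximum principle, it is a constant multiple of $B_1$. Therefore $B$ induces a conformal map of $\D/G$ onto $\Omega=B(\D)$. By Frostman's theorem, the relatively closed set $\D\setminus\Omega$ has capacity zero.

\emph{Step 3: filling in $\D\setminus\Omega$.} By Step 2 we can write
$$f=F\circ B,\qquad\log|a|=\Lambda\circ B,$$
with $F$ analytic and $\Lambda$ harmonic on $\Omega$. The functions $h_n$ in \eqref{hn} are $G$-invariant, so they also descend to $\Omega$. Relatively closed sets of capacity zero are removable for bounded harmonic and bounded analytic functions \cite[Sec.~3.6]{Ransford}. Thus the descended functions extend harmonically to $\D$, and by Harnack's theorem so does their increasing limit $-\Lambda$. Since $|F|\leq e^{-\Lambda}$ on $\Omega$, the function $F$ extends analytically to $\D$ too. The subharmonic function $2\Lambda+\log(1+|F|^2)$ is negative on the dense set $\Omega$, and so it is negative on all of $\D$ by the maximum principle.

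Lemma \ref{L:univ} now provides an analytic $p:\D\to\cS$ with $g\circ p=F$ and $L\circ p=\Lambda$. Its uniqueness statement gives $p\circ B=\pi$. In particular $p(\D)\subset R_\phi$, so $p=\pi\circ s$ for some analytic $s:\D\to\D$. Then $\pi\circ s\circ B=\pi$, and $s\circ B$ is a covering transformation. Hence $B$ is injective. Since $B$ is $G$-invariant, $G=\{e\}$.

To finish, let $Y=X^{1_{\{e\}}}$. By \eqref{orbit}, each $k_z$ with $z\in\D_0$ is an eigenvector of $Y^*$, and likewise of $Y$. So both $Y$ and $Y^*$ are analytic Toeplitz operators, and $Y$ is a scalar multiple of the identity. This scalar is $c_e^Y=c_e^X$, and its modulus is at most $\|X\|$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:alg}]
The functional $\tau$ is weakly continuous and contractive, and $\tau(I)=1$. So it is a normal state on $\cV(f)$. Let $\cW\subset\cV(f)$ be the von Neumann algebra generated by the $U_\gamma$.

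Take $z\in\D_0$ and a function $h$ which vanishes on $\Gamma z\setminus\{z\}$ but not at $z$. Evaluating $U_\gamma Xh$ and $U_\gamma XU_\gamma^{-1}h$ at $z$ by means of \eqref{coef}, we find that
\begin{equation}\label{tau}
\tau(U_\gamma X)=\sqrt{\gamma'(z)}\,c^X_{\gamma^{-1}}(\gamma z),\qquad\tau(U_\gamma XU_\gamma^{-1})=\tau(X).
\end{equation}
The first formula shows that $\tau(U_\gamma)=0$ for $\gamma\neq e$, and that
\begin{equation}\label{sep}
\tau(U_\gamma X)=0\mbox{ for all }\gamma\in\Gamma\implies X=0.
\end{equation}
Since $|\tau(U_\gamma X)|^2\leq\tau(X^*X)$, the state $\tau$ is faithful. The second formula in \eqref{tau}, with weak continuity, gives $\tau(WX)=\tau(XW)$ for $W\in\cW$ and $X\in\cV(f)$. In particular, $\tau$ is a faithful normal trace on $\cW$.

Let $X\in\cV(f)$ with $0\leq X\leq I$. For $W\in\cW$,
$$0\leq\tau(WXW^*)=\tau(XW^*W)\leq\tau(WW^*)=\tau(W^*W).$$
So $W\mapsto\tau(XW)$ is a positive functional on $\cW$ dominated by the trace. By the Radon--Nikodym theorem for von Neumann algebras \cite[Sec.~7.3]{KR}, it has the form $W\mapsto\tau(W_0W)$ for some $W_0\in\cW$. Now \eqref{sep} gives $X=W_0$. Thus $\cV(f)=\cW$.

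The $U_\gamma$ form an orthonormal basis of $L^2(\cW,\tau)$. In this basis, left multiplication by $U_{\gamma^{-1}}$ is the left regular representation, and so $\cW\cong L(\Gamma)$.

Finally, $W_\theta$ carries $T_f\otimes I$ to $T_\phi$ by Lemma \ref{L:comp}. The graph projection of $T_f\otimes I$ is that of $T_f$ tensored with $I$. Hence an operator $X$ on $H^2\otimes K_\theta$ satisfies $W_\theta XW_\theta^*\in\cV(\phi)$ if and only if all of its matrix entries lie in $\cV(f)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:equiv}]
If $0\neq X\in\cV(\phi,\psi)$, then $\Phi_X$ is non-zero somewhere on $\cZ$ by Lemma \ref{L:supp}. Proposition \ref{P:eq} shows that the components $R_\phi$ and $R_\psi$ meet, so they are equal. This proves the last statement.

$(ii)\implies(iii)$: Use the canonical factorizations.

$(iii)\implies(i)$: By Lemma \ref{L:comp}, both operators are direct sums of the same number of copies of $T_F$.

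$(i)\implies(ii)$: A unitary equivalence belongs to $\cV(\phi,\psi)$, so $R_\phi=R_\psi$. Thus the canonical factorizations are $\phi=f\circ\theta_1$ and $\psi=f\circ\theta_2$ with the same $f$. Let $m$ and $n$ be the degrees of $\theta_1$ and $\theta_2$. By Lemma \ref{L:comp}, there is a unitary $n\times m$ operator matrix $(V_{ij})$ with entries in $\cV(f)$. Since $\tau$ is a normal trace on $\cV(f)$,
$$m=\sum_j\tau\Big(\sum_iV_{ij}^*V_{ij}\Big)=\sum_i\tau\Big(\sum_jV_{ij}V_{ij}^*\Big)=n,$$
whether these sums are finite or not.
\end{proof}

\begin{Corollary}\label{C:irr}
Let $\phi\in N^+$. Then $T_\phi$ is reducible if and only if $\phi=F\circ\theta$ for some $F\in N^+$ and some inner $\theta$ of degree greater than one, or $\phi\circ\gamma=\phi$ for an automorphism $\gamma$ of $\D$ other than the identity. If $T_\phi$ is irreducible, then $T_\psi$ is unitarily equivalent to $T_\phi$ if and only if $\psi=\phi\circ\gamma$ for an automorphism $\gamma$ of $\D$.
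\end{Corollary}

\begin{proof}
Either condition makes $\cV(\phi)$ non-trivial, by Lemma \ref{L:comp} and Example \ref{E:auto}. If neither holds, then the inner function in the canonical factorization is an automorphism and $\Gamma$ is trivial. So $\cV(\phi)=\C I$ by Theorem \ref{T:alg}. The second statement follows from Theorem \ref{T:equiv}.
\end{proof}

\begin{Remark}
\begin{enumerate}
\item For a non-trivial free group, $L(\Gamma)$ has no minimal projections, and it is a factor unless $\Gamma\cong\mathbb{Z}$. So $T_\phi$ has a minimal reducing subspace if and only if $R_\phi$ is simply connected, and $\cV(\phi)$ is a factor unless $R_\phi$ is doubly connected.
\item It is essential that $R_\phi$ be the whole component of $\cS$, and not just $p_\phi(\D)$. For $\phi(z)=\exp((z+1)/(z-1))$, the image is a punctured disk, while $R_\phi$ is the disk and $\cV(\phi)\cong\cB(\ell^2)$. Step 3 of Lemma \ref{L:trace} is where this is used.
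\item We have not classified the operators $T_\phi$ up to similarity, and Theorem \ref{T:int} does not parametrize the individual members of $\cI(\phi,\psi)$.
\end{enumerate}
\end{Remark}

We close by returning to real Smirnov functions. Valences are counted with multiplicity, and $\C_\pm$ are the upper and lower half planes.

\begin{Example}\label{E:finite}
Let $\phi$ be a real Smirnov function of finite valence. By \cite{FR}, it is rational and has constant valences $d_+$ and $d_-$ on $\C_+$ and $\C_-$. Let $\phi=f\circ\theta$ be its canonical factorization. By Frostman's theorem, the valence of $\phi$ at almost every point is $\deg\theta$ times that of $f$. The valence of $f$, where it is positive, is at least the order of $\Gamma$. Hence $\Gamma$ is trivial and $m=\deg\theta$ is a common divisor of $d_+$ and $d_-$. So $\cV(\phi)$ is the algebra of $m\times m$ matrices, and the symmetric operator $T_\phi$ is a sum of $m$ copies of the irreducible operator $T_f$. If $d_+$ and $d_-$ are relatively prime, then $T_\phi$ is irreducible and determines $\phi$ up to an automorphism of $\D$.
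\end{Example}

\begin{Example}\label{E:cubic}
Let
$$\phi_c=s^3+cs,\qquad s(z)=i\,\frac{1+z}{1-z},\qquad c>0.$$
Each $\phi_c$ is a real Smirnov function with valence $2$ on $\C_+$ and valence $1$ on $\C_-\cup\R$. These functions therefore all have the same range and the same valence. However, the only critical value of $\phi_c$ in the disk is $2i(c/3)^{3/2}$. By Example \ref{E:finite}, the operators $T_{\phi_c}$ are irreducible, and no two of them are unitarily equivalent.
\end{Example}

\begin{Example}
Let $E$ be the union of $(-\infty,0]$ and $n$ disjoint, non-degenerate compact intervals in $(0,\infty)$, and let $\phi$ be a universal covering map of $\Omega=\C\setminus E$. Maps of this kind are used in \cite{FR} to prescribe ranges. The function $\phi$ omits a half-line and its radial limits lie in $E$ almost everywhere, so it is a real Smirnov function.

By Lemma \ref{L:comp} and the uniqueness of canonical pairs, $|a|$ is invariant under the covering group. Hence $p_\phi=p\circ\phi$, where $p:\Omega\to R_\phi$ satisfies $g(p(w))=w$. Since $\theta$ omits at most a set of capacity zero in $\D$, the set $R_\phi\setminus p(\Omega)$ has capacity zero. So $g$ is injective on a dense open set, and hence on $R_\phi$. Then $g(R_\phi)\cap E$ is a relatively open subset of $E$ of capacity zero, and it must be empty. Thus $p$ is a conformal map onto $R_\phi$, the inner function $\theta$ is an automorphism, and
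$$\cV(\phi)\cong L(\mathbb F_n),$$
where $\mathbb F_n$ is the free group on $n$ generators. For $n\geq2$, the reducing projections of this symmetric operator generate a free group factor.
\end{Example}

\end{document}
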